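# The sub-Riemannian Monge problem: a Brenier–McCann theorem without Lipschitz regularity, and a counterexample in general

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $M$ be a connected $n$-manifold with a smooth bracket-generating distribution $\Delta$ of constant rank $m<n$ and a smooth metric on $\Delta$. The sub-Riemannian distance $d$ is assumed complete. We study optimal transport for the cost $c=d^2/2$, with an absolutely continuous source measure $\mu$. We write $\Delta^k$ for the span of the brackets of length at most $k$.

**Known results.** Ambrosio and Rigot [AR] proved existence and uniqueness of the optimal map in the Heisenberg group. Agrachev and Lee [AL] proved it for two-generating distributions. Figalli and Rifford [FR, Theorem 3.2] proved it for compactly supported $\mu,\nu$ whenever $d$ is locally Lipschitz, in charts and off the diagonal, near $\operatorname{supp}(\mu\times\nu)$. This covers dimension three, medium-fat distributions, and generic distributions of rank at least three.

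Beyond the Lipschitz case, Badreddine [Ba] treated analytic rank-two structures in dimension four with $\dim\Delta^2\equiv3$. There are also metric results under non-branching and measure-contraction assumptions [CH, CM]. The unrestricted problem is recorded as open in [Ba] and, in October 2026, in [HZ, §1.5].

We remove the Lipschitz hypothesis for all but very degenerate geodesics. We then answer the unrestricted problem in the negative.

Let $\gamma:[0,1]\to M$ be a constant-speed minimizing geodesic from $y$ to $x\ne y$. Choose an orthonormal frame $X_1,\dots,X_m$ of $\Delta$ near $\gamma$, as in [FR, §5.3]. Let $u\in L^2([0,1],\mathbb R^m)$ be the control of $\gamma$. Let $E$ be the endpoint map from $y$, read in a chart at $x$, and let $E',E''$ be its derivatives at $u$.

**Definition.** The geodesic $\gamma$ is *flat* if there is a covector $\lambda\neq0$ such that $\lambda E'=0$ and the bilinear form $\lambda E''$ has finite rank.

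A non-flat geodesic may be abnormal of any corank, and it may satisfy the Goh condition.

**Theorem A.** *Let $\mu,\nu$ be probability measures with finite optimal cost, with $\mu$ absolutely continuous. Suppose that for $\mu$-a.e. $x$ and every $y\in\operatorname{supp}\nu\setminus\{x\}$, at least one of the following holds:*

- **(L)** *$d(\cdot,y)$ is Lipschitz in a chart near $x$;*
- **(N)** *some minimizing geodesic from $y$ to $x$ is not flat.*

*Then the optimal plan is unique and is induced by a map $T$. If $\phi$ is a Kantorovich potential, then at $\mu$-a.e. $x$ with $T(x)\ne x$ the approximate differential $\tilde d\phi(x)$ exists, and $T(x)=\exp_x(-\tilde d\phi(x))$.*

Case (L) contains the existence and uniqueness statement of [FR, Theorem 3.2]. Case (N) gives new classes.

**Corollary.** *The conclusion of Theorem A holds for all such $\mu,\nu$, and every complete metric on $\Delta$, in each of the following cases.*

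1. *At a.e. $x$, we have $\Delta^2_x+[\Delta,[\Delta,X]]_x=T_xM$ for every horizontal field $X$ with $X(x)\ne0$. This includes all $(2,3,5)$ distributions.*
2. *$\dim M\le4$, with no other assumption.*
3. *$\Delta$ belongs to a certain open dense set of rank-$m$ distributions, for any $2\le m<n$. The case $m=2$ is new.*

**Theorem B.** *For some $n$ there are a complete smooth sub-Riemannian structure of constant rank on $\mathbb R^n$ and a compact set $A$ of positive Lebesgue measure with the following properties. Let $\mu$ be normalized Lebesgue measure on $A$.*

1. *For some compactly supported $\nu$, the optimal plan from $\mu$ to $\nu$ is unique and splits almost every point in two. **No optimal map exists.***
2. *For another compactly supported $\nu'$, there are infinitely many optimal maps from $\mu$ to $\nu'$.*

Thus the hypothesis of Theorem A cannot be dropped. The example has very large dimension and is not analytic. I do not settle the problem for general analytic structures or general Carnot groups.

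## 2. Proof of Theorem A and the Corollary

By [V, Theorem 5.10], an optimal plan is concentrated on $\partial^c\phi$ for some $c$-concave, hence Borel, function $\phi:M\to[-\infty,\infty)$. Here $y\in\partial^c\phi(x)$ means that $\phi(x)$ is finite and
$$\phi(x')-\phi(x)\le c(x',y)-c(x,y)\qquad\text{for all }x'.\tag{2.1}$$

We work in countably many charts. Call $x$ a *cone point* if $\phi(x)$ is finite and there are an open ball $O\subset\mathbb R^n$ and constants $C,r_0>0$ such that
$$\phi(x+rv)\le\phi(x)+Cr\qquad(v\in O,\ 0<r<r_0).$$
The ball need not contain $0$. The next lemma is of classical Denjoy type. Rifford [R] used related one-sided arguments for the minimizing Sard conjecture.

**Lemma 1.** *At a.e. cone point $x$, the approximate differential $p=\tilde d\phi(x)$ exists, and $x\in\partial^c\phi(x)$ implies $p|_{\Delta_x}=0$.*

*Proof.* Cover the cone points by countably many sets $Z$ on which $\phi$ is bounded and $O,C,r_0$ are fixed, with $0\notin\overline O$ and $\operatorname{diam}Z<r_0\operatorname{dist}(0,O)$. Choose a linear function $l$ with $l\ge C$ on $O$. On $Z$, the function $\psi=\phi-l$ is nonincreasing for the order defined by the convex cone $\mathcal C=[0,\infty)\,O$. It has the bounded nonincreasing extension
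$$\tilde\psi(x')=\inf\big(\{\psi(x):x\in Z,\ x'-x\in\mathcal C\}\cup\{\sup\nolimits_Z\psi\}\big).$$
In a basis chosen inside $\mathcal C$, this function is monotone in each coordinate. Such functions are differentiable almost everywhere [CC].

The measurable set $Z'=\{\phi=\tilde\psi+l\}$ contains $Z$. By the density theorem, $\tilde d\phi=d\tilde\psi+l$ a.e. on $Z'$. By Fubini's theorem in flow boxes, for a.e. $x\in Z'$ and each $i$ there are arbitrarily small $t$ of both signs with $e^{tX_i}x\in Z'$. If $x\in\partial^c\phi(x)$, then $\phi(e^{tX_i}x)-\phi(x)\le t^2/2$. Hence $p(X_i)=0$. ∎

**Lemma 2.** *Let $y\in\partial^c\phi(x)\setminus\{x\}$ satisfy (L) or (N). Then $x$ is a cone point. If $p=\tilde d\phi(x)$ exists, then $y=\exp_x(-p)$.*

*Proof.* For the second assertion it suffices to prove
$$pE'=\langle u,\cdot\rangle.\tag{2.2}$$
Indeed, this multiplier identity says that $\gamma$ is the projection of a normal extremal with final covector $p$ [FR, §5.3]. We will use that $(\phi(x+rv)-\phi(x))/r\to p(v)$ locally in measure in $v$ as $r\downarrow0$.

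*Case (L).* The point $x$ is a cone point by (2.1). The functions $v\mapsto(c(x+rv,y)-c(x,y))/r$ are uniformly Lipschitz on bounded sets. So (2.1) implies that their lower limit is at least $p(v)$ for every $v$. Take any minimizing geodesic and any $b\in L^2$. The inequality $c(E(u+rb),y)\le\frac12\|u+rb\|^2$ and the Lipschitz property give $pE'b\le\langle u,b\rangle$. This proves (2.2).

*Case (N).* Put $\mathcal H=\ker E'\cap u^\perp$. Let $Q:\mathcal H\times\mathcal H\to\mathbb R^n/\operatorname{Im}E'$ be induced by $E''$. Since $\mathcal H$ has finite codimension, $\lambda Q$ has infinite rank for each nonzero $\lambda\perp\operatorname{Im}E'$.

Choose $a_0\in\mathcal H$ maximizing the rank of $Q(a_0,\cdot)$. This map is onto, by an argument familiar from locally linearly dependent operators [BS]. Let $I$ be its image, let $b$ be in its kernel, and let $a\in\mathcal H$. Then $Q(a_0+ta,b)=tQ(a,b)$. If $Q(a,b)\notin I$, the rank would increase for small $t\ne0$. So for any $\lambda$ annihilating $I$, the kernel of $\lambda Q$ has finite codimension, which forces $\lambda=0$.

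Consequently
$$\Phi(a,b)=\tfrac12E''(a,a)+E'b,\qquad(a,b)\in\mathcal H\times L^2,$$
is a submersion at $(a_0,b_0)$ for every $b_0$. Restrict to an $n$-dimensional affine subspace through $(a_0,b_0)$ on which $\Phi$ is a local diffeomorphism at that point. On this subspace,
$$r^{-1}\big(E(u+\sqrt r\,a+rb)-x\big)\longrightarrow\Phi(a,b)\quad\text{in }C^1_{\rm loc}.$$
Fix a small neighbourhood of $(a_0,b_0)$. For small $r$, its images under these maps contain a fixed ball $O$ centred at $\Phi(a_0,b_0)$. Since $a\perp u$, inequality (2.1) gives
$$\phi(x+rv)-\phi(x)\le r\big(\langle u,b_0\rangle+\tfrac12\|a_0\|^2+1\big)\qquad(v\in O,\ r\text{ small}).$$
Thus $x$ is a cone point. If $p$ exists, we obtain
$$pE'b_0-\langle u,b_0\rangle\le\tfrac12\|a_0\|^2+1-\tfrac12pE''(a_0,a_0)\qquad\text{for all }b_0.$$
A linear functional that is bounded above is zero, so (2.2) holds. ∎

**Proof of Theorem A.** For $\mu$-a.e. $x$ the two lemmas give the following. If $\partial^c\phi(x)\cap\operatorname{supp}\nu$ contains a point $y\ne x$, then $p=\tilde d\phi(x)$ exists and $y=\exp_x(-p)$. In that case $p|_{\Delta_x}\ne0$, so $x\notin\partial^c\phi(x)$.

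Hence every optimal plan is concentrated on a graph. Applying this to the average of two optimal plans gives uniqueness. ∎

The Corollary rests on the classical Goh and generalized Legendre forms (see [AS]).

**Lemma 3.** *A flat geodesic has a nonzero abnormal lift $\lambda_t$ that annihilates $\Delta^2$ for all $t$. For a.e. $t$ it also annihilates every $[X_j,[X_{u(t)},X_i]]$, where $X_u=\sum u_kX_k$.*

*Proof.* Let $P_t$ be the flow of $X_{u(\cdot)}$ from time $t$ to time $1$. Put $Y_i(t)=(P_t)_*X_i$ and $\lambda_t=P_t^*\lambda$. Then $E(u+v)$ is the endpoint of the solution of $\dot q=\sum v_i(t)Y_i(t)(q)$, $q(0)=x$. Thus $\lambda E'=0$ means that $\lambda_t\perp\Delta$, and
$$\lambda E''(v,v)=2\iint_{s<t}\sum_{i,j}v_i(t)v_j(s)\,\lambda\big(DY_i(t)Y_j(s)\big)(x)\,ds\,dt.$$
Taken on the whole square, this kernel has finite rank. So the symmetric operator representing $\lambda E''$ differs by a finite-rank operator from the Volterra operator with kernel
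$$G_{ij}(t,s)\mathbf 1_{s<t},\qquad G_{ij}(t,s)=\lambda\big([Y_j(s),Y_i(t)](x)\big).$$
This Volterra operator therefore has finite rank. Restricting to $[t_0,t_0+h]$ and rescaling, the operators on $L^2([0,1],\mathbb R^m)$ with kernels $G(t_0+ht,t_0+hs)\mathbf 1_{s<t}$ have uniformly bounded rank.

Rank is lower semicontinuous under norm limits, and integration has infinite rank. Letting $h\to0$ gives $G(t_0,t_0)=0$ for all $t_0$. This is the first assertion.

The jets of $Y_i(t)$ are Lipschitz in $t$, with $\dot Y_i=(P_t)_*[X_{u(t)},X_i]$ almost everywhere. So for a.e. $t_0$ the rescaled kernels, divided by $h$, converge uniformly to
$$(t-s)\mathbf 1_{s<t}\,\lambda_{t_0}\big([X_j,[X_{u(t_0)},X_i]]\big).$$
Double integration also has infinite rank, so these coefficients vanish. ∎

**Proof of the Corollary.** (1) The speed $|u(t)|$ is a nonzero constant. In Lemma 3, let $t\to1$ along suitable times at which $u(t)$ converges. This shows that no flat geodesic ends at a point satisfying the condition in (1).

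(2) We claim that at a.e. $x$ we have $\Delta_x^{k+1}\ne\Delta_x^k$ unless $\Delta^k_x=T_xM$. Otherwise there are a set $Z$ of positive measure and independent brackets $Z_1,\dots,Z_r$ of length at most $k$, with $r<n$, that span $\Delta^{k+1}$ on $Z$. Consider the smooth fields that lie in their span a.e. on $Z$. This class contains the $X_i$. It is stable under $[X_i,\cdot]$, because the differential of a smooth function vanishes a.e. on its zero set. This contradicts bracket generation.

So if $n\le4$, then a.e. either $\Delta^2=TM$, or $m=2$ and $\Delta^3=TM$. When $m=2$ and $X(x)\ne0$, we have $\Delta_x^2+[\Delta,[\Delta,X]]_x=\Delta_x^3$. Hence (1) applies.

(3) Chitour, Jean and Trélat [CJT] proved that, for a Whitney open dense set of distributions, every nonconstant singular curve has corank one and minimal order. Its abnormal lift is then unique up to a scalar. Minimal order implies that this lift does not identically annihilate $\Delta^2$ if $m\ge3$, and does not identically annihilate $\Delta^3$ if $m=2$. By Lemma 3, no geodesic is flat. ∎

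## 3. A Hölder construction of Nikodym type

A Nikodym set has positive measure, yet through each of its points passes a line that meets the set nowhere else. We build a quantitative relative of such a set. It gives a Hölder potential which, at each point of a set of positive measure, drops at a linear rate in both directions along some polynomial curve.

Let $\mathcal P$ be the space of real polynomials of degree at most $D$. The letter $C$ denotes constants that depend only on the fixed parameters of the construction.

**Proposition 4.** *There are an integer $D$, a Euclidean norm on $\mathcal P$, constants $c_0,C>0$ and $\alpha\in(0,1)$, a compact set $\Omega\subset[0,1]\times\mathcal P^2\times[0,6]$, and a compact set $K\subset[0,1]\times[0,1]^2$ of positive measure, with the following properties.*

*Let $(\xi,z)\in K$, and let $F:\mathcal P^2\to\mathbb R$ be $1$-Lipschitz. Call a triple $F$-optimal if it minimizes $U+F(p)$ among the triples $(\xi,p,U)\in\Omega$ with $p(\xi)=z$.*

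**(a)** *An $F$-optimal triple $(\xi,p,U)$ exists, and every $(\xi',p',U')\in\Omega$ satisfies*
$$U'+F(p')\ge U+F(p)+c_0|\xi'-\xi|-C|p'(\xi)-z|^\alpha.$$

**(b)** *If $(\xi,p,U)$ is optimal for two differentiable $1$-Lipschitz functions $F_1,F_2$, then $dF_1(p)=dF_2(p)$ on $\{a\in\mathcal P^2:a(\xi)=0\}$.*

### 3.1 Expansions

Put $N=10^{10}$. By the Weierstrass theorem there is a polynomial $P$, of some degree $D$, such that
$$|P|\le1\ \text{ on }[-3,3],\qquad P\ge0.99\ \text{ on }[-1,1],\qquad|P(s)|\le0.01\ \text{ for }3\le|s|\le7N.$$
Choose $\Gamma\ge2N^D$ so large that $|P(s)|\le\Gamma^l$ whenever $l\ge1$ and $|s|\le7N^{l+1}$. Scale a Euclidean norm on $\mathcal P$ so that
$$\|P(N^k\,\cdot-j)\|\le0.01\,N^{kD}\qquad(k\ge0,\ |j|\le4N^k).$$
Set
$$\Lambda=\{0\}\cup\{\pm(1-0.01/\Gamma)^i:i\in\mathbb Z\},\qquad\rho_k=(N\Gamma)^{-k},\qquad\alpha=\frac{\log10}{\log(10\Gamma)}.$$

An *expansion at* $\xi\in[0,1]$ is a sequence $\omega=(j_k,\zeta_k)_{k\ge0}$ in $\mathbb Z\times\Lambda$ with $|N^k\xi-j_k|\le3$ for all $k$ and $\sum\Gamma^k|\zeta_k|<\infty$. Write
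$$P_k(s)=P(N^ks-j_k),\qquad U_k=\sum_{l\ge k}\Gamma^l|\zeta_l|,\qquad R_k=\sum_{l\ge k}\zeta_lP_l,\qquad p_\omega=R_0.$$
Then $\|R_k\|\le0.01\,U_k$. Call $\omega$ *regular* if $U_0\le6$ and $U_{k+1}\le U_k/10$ for all $k$. To compare two expansions, put
$$e(\omega,\omega')=U_0(\omega')-U_0(\omega)+\|p_{\omega'}-p_\omega\|.$$

We use the following greedy procedure to expand a number $r$ at a point $\xi'$, starting from level $k$. Choose $j_k'$ with $|N^k\xi'-j_k'|\le1$. Round $r/P(N^k\xi'-j'_k)$ towards zero to the nearest element $\zeta_k'\in\Lambda$. Then $|\zeta_k'|\le|r|/0.99$, and the new remainder has modulus at most $0.01|r|/\Gamma$. Iterating represents $r$ exactly, with
$$\sum_{l\ge k}\Gamma^l|\zeta_l'|\le0.99^{-2}\,\Gamma^k|r|.$$

Now suppose that an expansion $\omega$ satisfies $|N^l\xi'-j_l|\le3$ for all $l<k$, and let $\eta\in\mathbb R$. Keep the first $k$ terms of $\omega$ and expand $R_k(\xi')+\eta$ greedily. This gives an expansion $\omega'$ at $\xi'$ with
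$$p_{\omega'}(\xi')=p_\omega(\xi')+\eta,\qquad e(\omega,\omega')\le-0.99\,U_k+1.04\,\Gamma^k|R_k(\xi')+\eta|.\tag{3.1}$$

For $\tau\in[0,1]$, let $k(\tau)$ be the least $k$ with $N^k\tau>6$. We put $k(0)=\infty$ and $U_\infty=0$.

**Lemma 5.** *Let $\omega$ be an expansion at $\xi$ with $U_0\le6$.*

**(i)** *If $e(\omega,\omega')\ge0$ for all expansions $\omega'$ at $\xi$ with $p_{\omega'}(\xi)=p_\omega(\xi)$, then $\omega$ is regular.*

**(ii)** *If $\omega$ is regular, $\xi'\in[0,1]$ and $\eta\in\mathbb R$, there is an expansion $\omega'$ at $\xi'$ with $p_{\omega'}(\xi')=p_\omega(\xi')+\eta$ and*
$$e(\omega,\omega')\le-\tfrac12U_{k(|\xi'-\xi|)}+C(|\eta|+|\eta|^\alpha).$$

**(iii)** *Fix $\xi$ and $k$. The values $p_\omega(\xi)$ of the regular expansions at $\xi$ with $U_k\le N^{-k}$ can be covered by $C(0.028)^k/\rho_k$ intervals of length $4\rho_k$.*

*Proof.* (i) Use (3.1) with $\xi'=\xi$ and $\eta=0$. Since $|P_l(\xi)|\le1$ and $\Gamma\ge2$,
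$$0.95\,U_k\le\Gamma^k|R_k(\xi)|\le U_k-\tfrac12U_{k+1}.$$
Hence $U_{k+1}\le U_k/10$.

(ii) Put $\tau=|\xi'-\xi|$. Let $k$ be the first index with $|N^k\xi'-j_k|>3$. Let $i\ge0$ be the first index with $(10\Gamma)^{-i}\le|\eta|$. If both are infinite, take $\omega'=\omega$.

We have $k\le k(\tau)$. If $k$ is finite, then $N^k\tau\le6N$, so $|N^l\xi'-j_l|\le7N^{l-k+1}$ for $l\ge k$. Thus $|P_l(\xi')|$ is at most $1$ for $l<k$, at most $0.01$ for $l=k$, and at most $\Gamma^{l-k}$ for $l>k$. It follows that
$$\Gamma^k|R_k(\xi')|\le0.01\,U_k+U_{k+1}\le0.11\,U_k,\qquad\Gamma^l|R_l(\xi')|\le U_l\quad(l<k).$$
The second estimate also holds when $k=\infty$.

If $i$ is finite, regularity and the choice of $\alpha$ give $U_i+\Gamma^i|\eta|\le C(|\eta|+|\eta|^\alpha)$. Apply (3.1) at level $\min(k,i)$. If $k\le i$, it gives $e\le-\frac12U_k+2\Gamma^k|\eta|$. If $i<k$, it gives $e\le-\frac12U_k+U_i+2\Gamma^i|\eta|$. Since $U_k\ge U_{k(\tau)}$, the claim follows.

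(iii) Regularity implies $|\zeta_0|\le6$ and $|\zeta_{l+1}|\le|\zeta_l|/\Gamma$. The hypothesis gives $|\zeta_k|\le\rho_k$. Let $l\le k$ be the first index with $|\zeta_l|\le\rho_k$. Then $|R_l(\xi)|\le2\rho_k$, so it suffices to count the initial words $(j_i,\zeta_i)_{i<l}$.

Each $j_i$ has at most $7$ values. Summing a geometric series gives
$$\sum_{\zeta\in\Lambda,\ |\zeta|\le a}|\zeta|^{1/2}\le400\,\Gamma a^{1/2}.$$
For $l\ge1$, sum successively over $\zeta_{l-1},\dots,\zeta_0$. The sum of $|\zeta_{l-1}|^{1/2}$ over all initial words of length $l$ is then at most $C(2800\sqrt\Gamma)^l$. Each word to be counted has $|\zeta_{l-1}|>\rho_k$. So their total number, over all $l\le k$, is at most
$$C(2800\sqrt\Gamma)^k\rho_k^{-1/2}=C(2800/\sqrt N)^k\rho_k^{-1}=C(0.028)^k/\rho_k.\qquad∎$$

### 3.2 Proof of Proposition 4

We use two expansions, together with a sparse sequence of lattice corrections. The corrections are needed only for (b).

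Identify $\mathcal P$ with $\mathbb R^{D+1}$ and put $k_0=0$. For $n\ge1$ define inductively
$$\varepsilon_n=\tfrac16\,4^{-n}\rho_{k_{n-1}}^2,\qquad\mathcal L_n=\varepsilon_n^{2/\alpha}\,\mathbb Z^{D+1}\subset\mathcal P.$$
Then choose $k_n>k_{n-1}$ so large that there are at most $2^{k_n}$ tuples $(v_1,\dots,v_n)$ with $v_i\in\mathcal L_i$ and $\|v_i\|^2\le6\varepsilon_i$.

A *configuration at $\xi$* consists of two expansions $\omega^1,\omega^2$ at $\xi$ and a sequence $v_n\in\mathcal L_n$, with finite weight
$$U=U_0(\omega^1)+U_0(\omega^2)+\sum_n\|v_n\|^2/\varepsilon_n.$$
Its polynomial is
$$p=\Big(p_{\omega^1}+\sum_{n\text{ odd}}v_n,\ \ p_{\omega^2}+\sum_{n\text{ even}}v_n\Big).$$
Since $\sum\varepsilon_n\le1$, we have $\|p\|\le(U+1)/2$.

The configurations with $U\le6$, with $\xi$ included as a variable, form a compact set in the product topology. On this set $U$ is lower semicontinuous. Also $p$ is continuous there, because
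$$\|\zeta_kP_k\|\le2^{-k},\qquad\|v_n\|\le2^{-n}\rho_{k_{n-1}}.\tag{3.2}$$
By dominated convergence, regularity is a closed condition, and each $U_k$ is continuous on regular expansions.

*The set $K$.* Let $B_k$ be the set of points $(\xi,p(\xi))\in[0,1]^3$ that come from configurations with $U\le6$, both expansions regular, and $U_k(\omega^1)+U_k(\omega^2)\le N^{-k}$. This set is compact.

Choose $n$ with $k_{n-1}\le k<k_n$, and consider the component of $p$ that does not contain $v_n$. The tuple $(v_1,\dots,v_{n-1})$ takes at most $2^k$ values. By (3.2), $\sum_{i>n}\|v_i\|\le\rho_k$. So by Lemma 5(iii), for fixed $\xi$, this component of $p(\xi)$ lies in a union of $C(0.056)^k/\rho_k$ intervals of length $C\rho_k$. Hence $|B_k|\le C(0.056)^k$.

Fix $k_*$ with $\sum_{k\ge k_*}|B_k|<1$. Let $K$ be a compact subset of $[0,1]^3\setminus\bigcup_{k\ge k_*}B_k$ of positive measure.

*The set $\Omega$.* Call a configuration *good* if $U\le6$, both expansions are regular, and
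$$U_k(\omega^1)+U_k(\omega^2)\ge N^{-k-k_*}\qquad\text{for all }k.\tag{3.3}$$
Let $\Omega$ consist of the triples $(\xi,p,U')$ for which some good configuration at $\xi$ has polynomial $p$ and weight $U\le U'\le6$. This set is compact.

*Proof of (a).* Minimize $U+F(p)$ over **all** configurations at $\xi$ with $p(\xi)=z$. Two greedy expansions give a value at most $F(0)+2.08$. A configuration with $U>6$ gives a value above $F(0)+2.5$. So a minimizer exists, and it has $U\le6$.

Replacing an expansion $\omega$ by $\omega'$ increases $U+F(p)$ by at most $e(\omega,\omega')$. By Lemma 5(i), both expansions of the minimizer are regular. The definition of $K$ gives (3.3) for $k\ge k_*$, and monotonicity of $U_k$ gives it for $k<k_*$. So the minimizer is good.

Now take any good configuration at $\xi'$, with polynomial $p'$ and weight at most $U'$. Apply Lemma 5(ii) to move its two expansions to $\xi$, taking for $\eta$ the two components of $z-p'(\xi)$. These are uniformly bounded. Keep the $v_n$ unchanged. The result is a configuration at $\xi$ whose polynomial equals $z$ at $\xi$.

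Put $\tau=|\xi'-\xi|$. Since $N^{-k(\tau)}\ge\tau/(6N)$, condition (3.3) shows that the value of this configuration is at most
$$U'+F(p')-\tfrac1{12}N^{-k_*-1}\tau+C|z-p'(\xi)|^\alpha.$$
This proves (a).

*Proof of (b).* The triple comes from a good configuration. By the proof of (a), this configuration minimizes both $U+F_1$ and $U+F_2$ among all configurations at $\xi$ with value $z$.

Let $a\in\mathcal P$ satisfy $a(\xi)=0$. For odd $n$, choose $a_n\in\mathcal L_n$ with $a_n=\varepsilon_na+O(\varepsilon_n^{2/\alpha})$. Replace $v_n$ by $v_n\pm a_n$. Then restore the value $z$ by applying Lemma 5(ii) to $\omega^1$, with $\xi'=\xi$ and $\eta=\mp a_n(\xi)=O(\varepsilon_n^{2/\alpha})$. This correction costs at most $C\varepsilon_n^2$.

Use minimality for $F_1$ with the plus sign and for $F_2$ with the minus sign. Adding the two inequalities and using the parallelogram law gives
$$0\le2\|a_n\|^2/\varepsilon_n+\varepsilon_n\big(dF_1(p)-dF_2(p)\big)(a,0)+o(\varepsilon_n).$$
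Hence $(dF_1(p)-dF_2(p))(a,0)\ge-2\|a\|^2$. Replacing $a$ by $ta$, with $t\to0$ of either sign, shows that the left side vanishes. Even $n$ handle the second component. ∎

## 4. A transversal in a Carnot group

Let $H=\mathbb R\ltimes\mathcal P^2$, with product
$$(\tau,a)(\xi,q)=(\tau+\xi,\ a+q(\cdot+\tau)).$$
This is a simply connected nilpotent Lie group. Write $|h|$ for the Euclidean norm on $\mathbb R\times\mathcal P^2$. Put $[\xi,p]=(\xi,p(\xi+\cdot))$. Then
$$(\tau,0)[\xi,p]=[\xi+\tau,p],\qquad(0,a)[\xi,p]=[\xi,\ p+a(\cdot-\xi)].\tag{4.1}$$

We use two standard facts about simply connected nilpotent Lie groups [CG, Chapter 1]. First, each is isomorphic to a closed group of upper unitriangular matrices. Second, if $H$ is a closed connected subgroup of such a group $G'$, there is a smooth map $\vartheta:\mathbb R^k\to G'$ such that $(h,y)\mapsto h\vartheta(y)$ is a diffeomorphism $H\times\mathbb R^k\to G'$.

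Fix an integer $\beta\ge4/\alpha$. By inserting rows and columns of the identity matrix, realize $H$ inside the subgroup $G_\beta$ of a full unitriangular group $G$. Here $G_\beta$ is the normal subgroup of matrices whose first $\beta-1$ superdiagonals vanish. Let $E_j$ be the elementary matrices on the first superdiagonal. Let $d_G$ be the left-invariant Carnot distance for which they are orthonormal.

**Lemma 6.** *There is a compact set $\Sigma\subset G$ with the following properties.*

1. *If $A_0\subset H$ is compact and has positive measure, then $A_0\Sigma$ has positive measure in $G$.*
2. *If $h\in H$, $\sigma,\sigma'\in\Sigma$ and $d_G(h\sigma,\sigma')\le r\le1$, then $|h|\le Cr^{\beta/2}$. In particular, the product map $H\times\Sigma\to G$ is injective.*

*Proof.* The quotient $\bar G=G/G_\beta$ is a Carnot group. Its balls of radius $r$ have measure proportional to $r^Q$ for some $Q$, and its horizontal curves lift to $G$ with the same length. We first build a $\frac12$-Hölder section over a set of positive measure.

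For each $k\ge0$, choose an ordered maximal $2^{-k}$-separated set in the closed unit ball of $\bar G$. It has at most $C2^{kQ}$ points. For each of its points $x$, remove from the unit ball the shell $\{|d(\cdot,x)-2^{-k}|<\kappa4^{-k}\}$. The total measure removed, over all $k$, is at most $C\kappa\sum2^{-k}$. So for small $\kappa>0$ a compact set $Y$ of positive measure remains.

For $y\in Y$, let $x_k(y)$ be the first point of the $k$-th net within distance $2^{-k}$ of $y$. If $y,y'\in Y$ and $d(y,y')<\kappa4^{-k}$, then $x_l(y)=x_l(y')$ for all $l\le k$.

Lift the sequence $x_0(y),x_1(y),\dots$ to $G$, preserving consecutive distances, so that the $k$-th lift depends only on $x_0(y),\dots,x_k(y)$. The lifts converge to a point $s(y)$ above $y$, which lies within $2^{2-k}$ of the $k$-th lift. Hence
$$d_G(s(y),s(y'))\le C\,d(y,y')^{1/2}.$$

Take $\vartheta$ as above for $H\subset G_\beta$, and put $\Sigma=\vartheta([0,1]^k)\,s(Y)$. Assertion 1 follows from Fubini's theorem for the fibration $G\to\bar G$.

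For assertion 2, write $\sigma=\theta s(y)$ and $\sigma'=\theta's(y')$, and put $g=\theta'^{-1}h\theta\in G_\beta$. Then $d_G(gs(y),s(y'))\le r$. So $d(y,y')\le r$, and therefore $d_G(gs(y),s(y))\le Cr^{1/2}$.

If a matrix is at distance $\rho$ from the identity, its entries on the $j$-th superdiagonal are iterated integrals bounded by $\rho^j$. Apply this to $s(y)^{-1}gs(y)\in G_\beta$. Since $s(y),\theta,\theta'$ are bounded, we get $\|h\theta-\theta'\|\le Cr^{\beta/2}$ in matrix norm. The inverse of the diffeomorphism $H\times\mathbb R^k\to G_\beta$ is Lipschitz on bounded sets, and the claim follows. ∎

## 5. Proof of Theorem B

A shortest path in our example passes through two gates. At the first gate it selects a polynomial curve. At the second it moves along that curve, and the two directions are equally good. Switching on a field to make geodesics branch is an idea of Mietton and Rizzi [MR]. Here Proposition 4 makes the branching occur on a set of positive measure.

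### 5.1 The structure

Let $\mathcal P_0=\{a\in\mathcal P^2:a(0)=0\}$. In the Lie algebra of $H\subset G$, put $V=\log(1,0)$ and $W(a)=\log(0,a)$. The map $W$ is linear.

Two large constants $L$ and $B$ will be fixed below, in this order. Let $b:\mathbb R\to[0,L]$ be smooth, supported in $[-1,1]$, and equal to $L$ on $[-\frac12,\frac12]$. On
$$M=\mathbb R\times\mathcal P_0\times\mathbb R\times G\ni(t,w,w_0,g),$$
declare a curve horizontal if, for some control $u$,
$$\dot g=\big(b(t)W(\dot w)+b(t-100)\,\dot w_0V\big)\,g+g\sum_ju_jE_j.\tag{5.1}$$
Its squared speed is $\dot t^2+\|\dot w\|^2+\dot w_0^2+B^2|u|^2$.

This defines a smooth structure of constant rank on $M\cong\mathbb R^n$. It is bracket generating because the $E_j$ generate the Lie algebra of $G$.

A solution of (5.1) has the form $g=\hat h\,g(0)\,\hat k$, where $\hat h\in H$ and $\hat k\in G$ start at the identity. The factor $\hat h$ is driven by the first term of (5.1), and $\hat k$ by the second. Both are bounded in terms of the length of the curve. So closed balls are compact, and $M$ is complete.

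### 5.2 The cost of a gate

For $\lambda$ in a Euclidean space (here $\mathcal P_0$ or $\mathbb R$) with $|\lambda|<1/L$, put
$$\Psi(\lambda)=\int_{-1}^1\Big(1-\sqrt{1-b(t)^2|\lambda|^2}\Big)\,dt.$$
This function is radial, has positive definite Hessian, and its gradient blows up at the boundary. So $\nabla\Psi$ is a diffeomorphism onto the whole space.

Let $J$ be the Legendre transform of $\Psi$. It is smooth, even, nonnegative and $1/L$-Lipschitz, with $J(0)=0$. Its gradient $\nabla J=(\nabla\Psi)^{-1}$ is injective.

Consider a path $(t,w)$ from $t_0\le-1$ to $t_1\ge1$ with $\int b(t)\,dw=a$. Put $\lambda=\nabla J(a)$. The Cauchy–Schwarz inequality gives
$$\sqrt{\dot t^2+|\dot w|^2}\ge\dot t\sqrt{1-b^2|\lambda|^2}+b\,\lambda\cdot\dot w.$$
Integrating, we obtain
$$\text{length}\ge t_1-t_0+J(a).\tag{5.2}$$
Given the initial point, equality holds for exactly one path up to parametrization. It is the one with $t$ increasing and $dw/dt=b\lambda/\sqrt{1-b^2|\lambda|^2}$. Its total displacement in $w$ depends only on $a$.

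### 5.3 Two closed sets that are equidistant from a set of positive measure

Define
$$A_0=\{[\xi,q]:(\xi,q(\xi))\in K,\ \|q-q(\xi)\|\le1\},$$
$$A=[-3,-2]\times\{\|w\|\le1\}\times[0,1]\times A_0\Sigma.$$
By Lemma 6, $A$ is compact and has positive measure. Define also
$$S^\pm=\big\{(110+U,\ w,\ w_0,\ [\xi\pm2,p]\,\sigma):(\xi,p,U)\in\Omega,\ \sigma\in\Sigma,\ w\in\mathcal P_0,\ w_0\in\mathbb R\big\}.$$
These sets are closed. By Lemma 6, their projections to $G$ are disjoint, and a point of $S=S^+\cup S^-$ determines its sign, its triple and its $\sigma$.

For $h=[\xi,q]\in A_0$, put
$$F_h(p)=J\big((p-q)(\xi+\cdot)-(p-q)(\xi)\big).$$
Fix $L\ge\max(2,2/c_0)$ so large that every $F_h$ is $1$-Lipschitz and is at most $1$ on the polynomials occurring in $\Omega$.

Let $x=(t,w,w_0,h\sigma)\in A$, with $h=[\xi,q]$. Let $(\xi,p,U)$ be an $F_h$-optimal triple at $(\xi,q(\xi))$, and put
$$\ell(x)=110-t+J(2)+U+F_h(p)\in[112,121].$$

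**Proposition 7.** *If $B$ is large enough, the following hold.*

1. *$d(x,S^+)=d(x,S^-)=\ell(x)$ for all $x\in A$.*
2. *Along any shortest path from $x\in A$ to $S$, the $G$-component is constant after arclength $106$.*
3. *Two points of $A$ with a common nearest point in $S$ differ at most in their $t$-coordinate.*

*Proof. Upper bound.* Take $u=0$. Cross the first gate optimally with $a=(p-q)(\xi+\cdot)\in\mathcal P_0$. Cross the second gate optimally with $\int b(t-100)\,dw_0=\pm2$. Stop at $t=110+U$. By (4.1) and (5.2), this path ends in $S^\pm$ and has length $\ell=\ell(x)$.

*Lower bound.* Consider any path of length at most $\ell$ from $x$ to a point of $S^\pm$ with data $(\xi',p',U')$ and $\sigma'$. Let $\ell_1$ be the Euclidean length of its $(t,w,w_0)$-projection, and let $r=\int|u|$. By Minkowski's inequality, its squared length is at least $\ell_1^2+B^2r^2$. Taking $B\ge121$ ensures $r\le1$.

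The path is too short to return to $t\le1$ after reaching $t=99$. Cut it at its last visit to $t=50$ before it first reaches $t=99$. The first part meets only the first gate, and the second part meets only the second gate. So the final value of $\hat h$ is $(\tau,0)(0,a)$, where $a=\int b(t)\,dw$ and $\tau=\int b(t-100)\,dw_0$.

Put $p_1=q+a(\cdot-\xi)$. Then $p_1(\xi)=q(\xi)$ and $J(a)=F_h(p_1)$. Applying (5.2) to both parts gives
$$\ell_1\ge110+U'-t+F_h(p_1)+J(\tau).\tag{5.3}$$

The endpoint condition reads $[\xi+\tau,p_1]\,\sigma\hat k=[\xi'\pm2,p']\,\sigma'$, where $d_G(1,\hat k)\le r$. Apply Lemma 6 to $[\xi'\pm2,p']^{-1}[\xi+\tau,p_1]$. Since $\Omega$ is compact, we get
$$|\xi+\tau-(\xi'\pm2)|+\|p_1-p'\|\le Cr^{\beta/2}.\tag{5.4}$$
Since $\alpha\beta/2\ge2$ and $1/L\le c_0/2$, this implies
$$|p'(\xi)-q(\xi)|^\alpha\le Cr^2,\qquad F_h(p_1)\ge F_h(p')-Cr^2,\qquad J(\tau)\ge J(2)-\tfrac{c_0}2|\xi'-\xi|-Cr^2.$$

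Combining these bounds with (5.3) and Proposition 4(a) gives
$$\ell_1\ge\ell+\tfrac{c_0}2|\xi'-\xi|-C_0r^2,$$
where $C_0$ does not depend on $B$, on $x$ or on the path. Using $\ell_1^2\ge\ell^2+2\ell(\ell_1-\ell)$, we conclude that
$$\ell^2\ge(\text{length})^2\ge\ell^2+c_0\ell\,|\xi'-\xi|+(B^2-242\,C_0)\,r^2.$$
Fix $B\ge121$ with $B^2>242\,C_0$. Then the length equals $\ell$, which proves assertion 1.

*The equality case.* We also obtain $r=0$ and $\xi'=\xi$. By (5.4), $\tau=\pm2$ and $p_1=p'$, and hence $\sigma'=\sigma$. Comparing (5.3) with the definition of $\ell$ shows that $(\xi,p',U')$ is $F_h$-optimal and that both parts of the path attain equality in (5.2). So the path passes $t=101$ at arclength $101-t+J(a)+J(2)\le106$. This proves assertion 2.

Finally, the endpoint determines $\xi,p',U'$ and $\sigma$. On polynomials $v$ that vanish at $\xi$,
$$dF_h(p')\,v=\nabla J(a)\cdot v(\xi+\cdot).$$
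By Proposition 4(b), the endpoint therefore determines $\nabla J(a)$, and hence $a$. This determines $q=p'-a(\cdot-\xi)$ and the displacements of $w$ and $w_0$. So the endpoint determines every coordinate of $x$ except $t$, which is assertion 3. ∎

### 5.4 Nonexistence

Put $f=d(\cdot,S)$, so that $f=\ell$ on $A$. Define
$$\mathcal R^\pm=\{(x,y):x\in A,\ d(x,y)=110,\ d(y,S^\pm)=f(x)-110\}.$$
These sets are compact, and each projects onto $A$ by Proposition 7(1). They are disjoint by Proposition 7(2), because $S^+$ and $S^-$ have disjoint projections to $G$. Their union is
$$\mathcal R=\{(x,y):x\in A,\ d(x,y)=f(x)-f(y)=110\}.$$

Choose Borel maps $T^\pm$ on $A$ whose graphs lie in $\mathcal R^\pm$. Put
$$\pi=\tfrac12(\mathrm{id},T^+)_\#\mu+\tfrac12(\mathrm{id},T^-)_\#\mu,$$
and let $\nu$ be the second marginal of $\pi$. It has compact support.

Since $f$ is $1$-Lipschitz for $d$, every coupling $\pi'$ of $\mu$ and $\nu$ satisfies
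$$\Big(\int d^2\,d\pi'\Big)^{1/2}\ge\int d\,d\pi'\ge\int f\,d\mu-\int f\,d\nu=110.$$
Equality holds throughout exactly when $\pi'$ is concentrated on $\mathcal R$. So $\pi$ is optimal, and every optimal plan is concentrated on $\mathcal R$.

Suppose that $(x_1,y)$ and $(x_2,y)$ both lie in $\mathcal R$. A point of $S$ nearest to $y$ is then nearest to both $x_1$ and $x_2$. By Proposition 7(3), these points differ at most in $t$. Since $\ell(x_1)=f(y)+110=\ell(x_2)$, they coincide.

Thus $\mathcal R$ is a compact graph over the *target* variable, and a plan concentrated on it is determined by $\nu$. Hence $\pi$ is the only optimal plan. It is not induced by a map, because $T^+(x)\ne T^-(x)$ for every $x$.

For a continuous cost and a nonatomic source, the Monge infimum equals the Kantorovich minimum [P]. So the Monge infimum is not attained. This proves part 1 of Theorem B.

### 5.5 Nonuniqueness

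Write $A=[-3,-2]\times A'$. For $x'\in A'$, choose in a Borel way points $y^\pm(x')\in S^\pm$ nearest to $(-2,x')$. Since $\ell(t,x')=\ell(-2,x')+(-2-t)$, these are also nearest points of $S$ to $(t,x')$ for all $t\in[-3,-2]$.

For a Borel set $I\subset[-3,-2]$ of measure $\frac12$, define
$$T_I(t,x')=\begin{cases}y^+(x')&\text{if }t\in I,\\ y^-(x')&\text{if }t\notin I.\end{cases}$$
The measure $\nu'=(T_I)_\#\mu$ does not depend on $I$, and it has compact support in $S$. Each $T_I$ sends every point to a nearest point of $S$, so each is optimal. Sets $I$ that differ on a set of positive measure give different maps. This proves part 2. ∎
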